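\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{example}{Example}

\DeclareMathOperator{\avg}{\mathbb E}
\newcommand{\zlp}{z_{\rm LP}}
\newcommand{\zip}{z_{\rm IP}}

\title{The Integrality Gap of the Standard Linear Program\\ for Correlation Clustering is Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Correlation clustering asks for a partition of a set that disagrees as little as possible with similarity labels given on all of its pairs. Its standard linear programming (LP) relaxation is defined by the triangle inequalities. The integrality gap of this relaxation is at least $2$, and the best known upper bound has been $2.06$ since 2015. We prove that the gap is exactly $2$. More precisely, we give a deterministic polynomial-time algorithm that returns a partition of cost at most twice the LP value, also for weights satisfying the probability constraints. The main tool is the contraction inequality, a necessary condition for optimality in the LP, obtained by comparing two nearby elements through every third element. Together with a positive semidefinite kernel, it reduces the theorem to inequalities on a single pair and a single triangle, which we verify by hand.
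\end{abstract}

\section{Introduction}
\label{sec:intro}

In applications such as record linkage and community detection, the data consist of pairwise judgments of similarity. These judgments are seldom transitive, and \emph{correlation clustering} is the problem of finding the closest equivalence relation. The problem is NP-hard~\cite{BBC04} and APX-hard~\cite{CGW05}. Its basic lower bound is the LP relaxation defined by the triangle inequalities~\cite{GW90}. In this paper we determine the worst-case quality of this bound.

\subsection{Problem statement}

An instance consists of a set $V$ of $n$ elements and a rational weight $p_{uv}\in[0,1]$ for every unordered pair of distinct elements. A partition of $V$ pays $p_{uv}$ if it separates $u$ and $v$, and pays $1-p_{uv}$ otherwise. The case $p_{uv}\in\{0,1\}$ is the usual problem on complete signed graphs. The general case is known as correlation clustering with \emph{probability constraints}~\cite{ACN08}. Let $\zip$ be the minimum cost of a partition. The standard relaxation is
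\begin{align}
\zlp=\min\quad & \sum_{\{u,v\}} \big(p_{uv}x_{uv}+(1-p_{uv})(1-x_{uv})\big) \tag{LP}\label{lp}\\
{\rm s.t.}\quad & x_{uv}\le x_{uw}+x_{wv}, \quad \text{for all distinct } u,v,w\in V,\nonumber\\
& 0\le x_{uv}\le 1, \quad \text{for all distinct } u,v\in V.\nonumber
\end{align}
Its binary solutions are the partitions of $V$, with $x_{uv}=1$ when $u$ and $v$ are separated. The \emph{integrality gap} is the smallest $\alpha$ such that $\zip\le\alpha\zlp$ for all instances. The following instance, due to Charikar, Guruswami and Wirth~\cite{CGW05}, shows that the gap is at least $2$.

\begin{example}\label{ex:star}
Let $V=\{0,1,\dots,k\}$, let $p_{0v}=1$ for $v\ge1$, and let all other weights be zero. Setting $x_{0v}=\frac12$ and all other variables to one gives $\zlp\le k/2$. A partition that places $j$ other elements with $0$ costs at least $k-j+\binom j2\ge k-1$. Hence $\zip\ge(2-2/k)\zlp$.
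\end{example}

\subsection{Rounding the standard relaxation}

The upper bound $4$ on the gap was proved in~\cite{CGW05}. Ailon, Charikar and Newman~\cite{ACN08} lowered it to $2.5$ by \emph{pivoting}: a random element starts a cluster, every other element joins it with a probability determined by the LP solution, and the cluster is removed. The analysis reduces to an inequality on each triangle. Chawla, Makarychev, Schramm and Yaroslavtsev~\cite{CMSY15} obtained $2.06$ with nonlinear joining probabilities. They also showed that this triangle-by-triangle analysis cannot give a factor below $2.025$ for any choice of rounding functions. To our knowledge, the interval $[2,2.06]$ has not been narrowed since.

The factor $2$ is known for two related problems. One is cluster deletion, in which dissimilar pairs may not share a cluster~\cite{VGW18}. The other is the problem of covering all inconsistent triangles by pairs~\cite{AT26}.

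\subsection{Stronger relaxations}

Later progress on approximation algorithms has used larger relaxations. Cohen-Addad, Lee and Newman~\cite{CLN22} obtained the ratio $1.994+\epsilon$ from the Sherali--Adams hierarchy, and this was improved to $1.73+\epsilon$ in~\cite{CLLN23}. The cluster LP of~\cite{CCLLNV24} has a variable for every subset of $V$. Garc\'ia-Soriano and Schohn~\cite{GS26} recently showed that its gap is at most $1.3865$. These results compare a partition with a lower bound that may exceed $\zlp$, so they give no upper bound on the gap of Problem~\eqref{lp}. Our result concerns this gap, and does not improve the best approximation ratio.

\subsection{Our contribution}

We prove that $\zip\le2\zlp$ for every instance, and that a partition attaining this bound can be found by solving $O(n^2)$ instances of Problem~\eqref{lp}.

One step of our proof has a parallel in the work of De Rosa and Khajavirad~\cite{DK21} on joint object matching. Correlation clustering is the case in which every object has one element, a case they exclude. They express consistency by triangle inequalities and build a certificate of LP optimality as follows: for each matched pair, they compare the data of its two members toward a third object, and they sum these comparisons over all third objects. This gives a \emph{sufficient} condition for a planted solution to be optimal. We use comparisons of the same kind to obtain a \emph{necessary} condition for a fractional solution to be optimal, which we call the contraction inequality. Roughly, it says that an optimal solution can keep similar elements at small positive distances only if many third elements distinguish between them. The analyses of~\cite{ACN08,CMSY15} use only the feasibility of $x$, and optimality is the additional information that lets us pass below $2.025$.

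Several ingredients are borrowed. We use pivoting and rounding functions as in~\cite{ACN08,CMSY15}, and derandomize as in~\cite{vZW09,CMSY15}. Positive semidefinite constraints on triangle counts are the basic device of flag algebras~\cite{Raz07}, and were applied to the cluster LP in~\cite{CCLLNV24}. Solving the LP again after every step is the principle of iterative rounding~\cite{Jain01}.

Section~\ref{sec:opt} derives two properties of optimal LP solutions. Section~\ref{sec:gap} uses them to construct a cluster whose cost is at most twice the LP cost that it removes, and deduces the main theorem. Throughout, we write $z_+=\max\{z,0\}$.

\section{Optimal solutions of the LP relaxation}
\label{sec:opt}

\subsection{Aligned solutions}

We call a feasible solution $x$ \emph{aligned} if $p_{uv}=1$ whenever $x_{uv}\le\frac14$, and $p_{uv}=0$ whenever $x_{uv}\ge\frac34$. If an optimal solution is not aligned, the instance can be simplified at no loss.

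\begin{proposition}\label{p:flip}
Let $x$ be optimal for Problem~\eqref{lp}, and let $\{u,v\}$ be a pair at which it is not aligned. Replace $p_{uv}$ by $1$ if $x_{uv}\le\frac14$, and by $0$ if $x_{uv}\ge\frac34$. Let $\eta>0$ be the absolute change of the weight, and let $\zlp'$ be the new LP value. Then $\zlp'\le\zlp-\eta/2$. Moreover, a partition of cost at most $2\zlp'$ in the new instance has cost at most $2\zlp$ in the original one.
\end{proposition}

\begin{proof}
The objective value of $x$ decreases by $\eta|1-2x_{uv}|\ge\eta/2$. The cost of any partition changes by at most $\eta$.
\end{proof}

\subsection{The contraction inequality}

Fix an aligned optimal solution $x$. The relation $x_{uv}=0$ divides $V$ into \emph{classes} $V_1,\dots,V_N$, of sizes $m_1,\dots,m_N$. Pairs within a class have weight one and LP cost zero. For $i\ne j$, all pairs between $V_i$ and $V_j$ have the same length $x_{ij}>0$, and we denote their average weight by $p_{ij}$. We set $x_{ii}=0$.

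An \emph{edge} $e$ consists of a sign $\sigma(e)\in\{+1,-1\}$ and a length $x(e)\in(0,1]$, subject to the rule
\begin{equation}\label{range}
x(e)<\tfrac34\ \text{ if $e$ is positive},\qquad x(e)>\tfrac14\ \text{ if $e$ is negative}.
\end{equation}
A \emph{triangle} is a triple of edges whose lengths satisfy the triangle inequalities. For a triangle $(e_1,e_2,e_3)$ we write $x_1=x(e_1)$, $\sigma_1=\sigma(e_1)$, and similarly for other functions of one or two edges.

Let $e_{ij}=e_{ji}$ be a random edge of length $x_{ij}$ that is positive with probability $p_{ij}$. These edges are independent for different pairs of classes, and they satisfy~\eqref{range} because $x$ is aligned. Let $e'_{ij}$ be an independent copy of $e_{ij}$. For a symmetric function $H$ of three edges and a symmetric function $J$ of two edges, define
\[
\Sigma_3[H]=\sum_{i<j<k}m_im_jm_k\avg H(e_{ij},e_{ik},e_{jk}),\qquad
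\Sigma_2[J]=\frac12\sum_{i\ne j}m_i^2m_j\avg J(e_{ij},e'_{ij}),
\]
where the second sum is over ordered pairs. Finally, let $\ell(e)=(1-6x(e))_+$ and
\[
L(e_1,e_2,e_3)=
\begin{cases}
-\min\{\ell_1,\ell_2,\ell_3\} & \text{if no edge is negative},\\
\ell_1+\ell_2+\ell_3 & \text{if exactly one edge is negative},\\
0 & \text{otherwise}.
\end{cases}
\]
By~\eqref{range}, $\ell$ vanishes on negative edges. Since $\ell$ depends only on the length, we may also regard it as a function of two edges of equal length.

\begin{proposition}[Contraction inequality]\label{p:contract}
Every aligned optimal solution satisfies $\Sigma_3[L]\ge\Sigma_2[\ell]$.
\end{proposition}

\begin{proof}
Fix a radius $r\in(0,\frac16]$ and a class $i$. Let $\pi(j)=i$ if $x_{ij}\le r$, and $\pi(j)=j$ otherwise. The lengths $x_{\pi(j)\pi(k)}$ define a feasible solution of Problem~\eqref{lp}. Since $x$ is optimal and $\avg\sigma(e_{jk})=2p_{jk}-1$, we have
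\[
\sum_{j<k}m_jm_k\avg[\sigma(e_{jk})]\,\big(x_{\pi(j)\pi(k)}-x_{jk}\big)\ge0 .
\]
A pair $\{i,j\}$ contributes $-m_im_jx_{ij}$ if $x_{ij}\le r$, and zero otherwise. Multiply the inequality by $m_i$, sum over $i$, and group the remaining terms by triples of classes. With $\ell^r(e)=2x(e)\mathbf 1\{x(e)\le r\}$, we obtain
\begin{equation}\label{radius}
\Sigma_3[R^r]\ge\Sigma_2[\ell^r].
\end{equation}
Here $R^r$ is the sum, over the three vertices of a triangle, of the signed change in the length of the opposite edge when the ball around that vertex is contracted. Edges of length at most $r$ are positive. Hence, for $x_1\le x_2\le x_3$,
\[
R^r=
\begin{cases}
0 & \text{if } r<x_1,\\
(\sigma_2-\sigma_3)(x_3-x_2) & \text{if } x_1\le r<x_2,\\
(2-\sigma_3)x_3-x_1-x_2 & \text{if } x_2\le r<x_3,\\
-x_1-x_2-x_3 & \text{if } x_3\le r.
\end{cases}
\]
We now use $x_3\le x_1+x_2$. If no edge is negative, then $R^r\le-\ell^r(e_3)$. If exactly one edge is negative, then $R^r\le\ell^r(e_1)+\ell^r(e_2)+\ell^r(e_3)$. If at least two edges are negative, then $R^r=0$. Since
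\[
\int_0^{1/6}\ell^r(e)\,\frac{dr}{2r^2}=\ell(e),
\]
integrating~\eqref{radius} against $dr/(2r^2)$ proves the statement.
\end{proof}

Optimality cannot be dropped from Proposition~\ref{p:contract}.

\begin{example}
Let $n=3$, let all weights equal one, and let all lengths equal $\frac1{12}$. This solution is feasible and aligned, but $\Sigma_3[L]=-\frac12$ and $\Sigma_2[\ell]=\frac32$.
\end{example}

\section{The integrality gap}
\label{sec:gap}

\begin{theorem}\label{main}
There is a deterministic polynomial-time algorithm that, for any weights $p_{uv}\in[0,1]$, returns a partition of cost at most $2\zlp$. Consequently, the integrality gap of Problem~\eqref{lp} equals $2$, both for complete signed graphs and under probability constraints.
\end{theorem}

The proof consists of six lemmata. The first gives two local conditions under which one cluster can be removed at factor $2$. The other five verify these conditions.

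\subsection{A sufficient condition for removing a cluster}

We keep the aligned optimal solution $x$ and the notation of Section~\ref{sec:opt}. For a positive edge of length $x$, let $s=2x$ and $t=1-2x$. For a negative edge, let $y=1-x$. Define
\[
a(e)=-t\ \text{ if $e$ is positive},\qquad a(e)=2y\ \text{ if $e$ is negative}.
\]
Twice the LP cost of an edge, minus its cost in a partition, equals $a(e)$ if its ends are separated and $a(e)+\sigma(e)$ otherwise. For a set $S$ of classes, put
\begin{equation}\label{phi}
\Phi(S)=\sum_{\substack{j<k\\ \{j,k\}\cap S\ne\emptyset}}m_jm_k\avg a(e_{jk})
+\sum_{\substack{j<k\\ \{j,k\}\subseteq S}}m_jm_k\avg\sigma(e_{jk}).
\end{equation}
Suppose that the union of the classes in $S$ is made a cluster. Then $\Phi(S)\ge0$ says exactly that the pairs meeting this cluster cost at most twice their LP cost.

We divide edges into six types, and define three functions $f,c,h$ as follows.
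\begin{center}
\begin{tabular}{lllccc}
\toprule
sign & type & range & $f$ & $c$ & $h$\\
\midrule
$+$ & short & $\frac12\le t<1$ & $1$ & $-1$ & $1-2s$\\[3pt]
$+$ & medium & $0<t<\frac12$ & $\frac{3t}{1+t}$ & $\frac{3t}{1+t}$ & $1-2t$\\[3pt]
$+$ & long & $-\frac12<t\le0$ & $0$ & $0$ & $1$\\[3pt]
$-$ & light & $0\le y<\frac15$ & $\frac34y$ & $-3y$ & $\frac12$\\[3pt]
$-$ & moderate & $\frac15\le y<\frac12$ & $\frac54y$ & $0$ & $1$\\[3pt]
$-$ & heavy & $\frac12\le y<\frac34$ & $1$ & $0$ & $1$\\
\bottomrule
\end{tabular}
\end{center}
On positive edges with $0\le t\le\frac12$, the function $f$ is increasing in $t$ and satisfies
\begin{equation}\label{ft}
t=\tfrac13(1+t)f,\qquad 2t\le f\le3t.
\end{equation}
For two edges, define
\[
F(e,e')=
\begin{cases}
\frac85f(e)f(e') & \text{if each of $e,e'$ is light or moderate},\\
f(e)f(e') & \text{otherwise},
\end{cases}
\]
and
\[
K(e,e')=\tfrac13\,c(e)c(e')\min\{h(e),h(e')\}.
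\]
We always have $F(e,e')\le\min\{f(e),f(e')\}$. Moreover, $K(e,e')$ can be positive only if both edges are medium, or if each is short or light. For two light edges, $K=\frac32yy'$. For a short edge and a light edge, $K\le y/2$.

For a triangle, let
\begin{equation}\label{T}
T=\sum_{k=1}^3\big(a_k(f_i+f_j-F_{ij})+\sigma_kF_{ij}\big),\qquad Q=K_{12}+K_{13}+K_{23},
\end{equation}
where $\{i,j\}=\{1,2,3\}\setminus\{k\}$. For two edges of equal length, let
\[
D(e,e')=a(e)+a(e')+\sigma(e)f(e')+\sigma(e')f(e).
\]

\begin{lemma}\label{l:cert}
Suppose that
\begin{align}
D+\ell&\ge K &&\text{for any two edges of equal length},\tag{C1}\label{c1}\\
T&\ge Q+L &&\text{for every triangle}.\tag{C2}\label{c2}
\end{align}
Then a nonempty set $S$ of classes with $\Phi(S)\ge0$ exists and can be found in deterministic polynomial time.
\end{lemma}

\begin{proof}
For each class $i$ we form a random set $S_i$ containing $i$. Draw the edges $e_{ij}$, and toss one coin that shows heads with probability $\frac58$. Given these outcomes, the classes $j\ne i$ join $S_i$ independently. If $e_{ij}$ is light or moderate, then $j$ joins with probability $\frac85f(e_{ij})\le1$ on heads, and does not join on tails. Otherwise $j$ joins with probability $f(e_{ij})$.

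Given the edges, class $j$ therefore joins with probability $f(e_{ij})$, and two distinct classes $j,k\ne i$ both join with probability $F(e_{ij},e_{ik})$. In~\eqref{phi}, the pair $\{i,j\}$ has expected contribution
\[
m_im_j\big(\avg a(e_{ij})+\avg\sigma(e_{ij})\avg f(e_{ij})\big)=\tfrac12m_im_j\avg D(e_{ij},e'_{ij}).
\]
A pair $\{j,k\}$ not containing $i$ contributes $m_jm_k$ times the expectation of the term of $T(e_{ij},e_{ik},e_{jk})$ indexed by $e_{jk}$. Hence
\begin{equation}\label{expect}
\sum_im_i\avg\Phi(S_i)=\Sigma_3[T]+\Sigma_2[D].
\end{equation}
Next, $\min\{h,h'\}=\int_0^1\mathbf 1\{\theta<h\}\mathbf 1\{\theta<h'\}\,d\theta$ for $h,h'\in[0,1]$. Expanding the square below, we obtain
\begin{equation}\label{psd}
\Sigma_3[Q]+\Sigma_2[K]=\frac16\sum_im_i\int_0^1\Big(\sum_{j\ne i}m_j\avg\big[c(e_{ij})\mathbf 1\{\theta<h(e_{ij})\}\big]\Big)^2d\theta\ge0 .
\end{equation}
Conditions~\eqref{c1} and~\eqref{c2}, together with~\eqref{expect}, \eqref{psd} and Proposition~\ref{p:contract}, give
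\[
\sum_im_i\avg\Phi(S_i)\ge\big(\Sigma_3[Q]+\Sigma_2[K]\big)+\big(\Sigma_3[L]-\Sigma_2[\ell]\big)\ge0 .
\]
Thus, for some $i$ and some outcome of the coin, the conditional expectation of $\Phi(S_i)$ is nonnegative. We find such a choice by trying all $2N$ possibilities. Given the coin, the classes join independently with known rational probabilities, and the expectation of $\Phi$ is an explicit multilinear polynomial of degree two in these probabilities. We round them to $0$ or $1$ one at a time without decreasing this polynomial. The resulting set contains $i$ and has $\Phi(S)\ge0$.
\end{proof}

The next example shows how $Q$ and $L$ work together.

\begin{example}
The positive triangle with lengths $\frac1{10},\frac25,\frac12$ has $T=-\frac1{10}$, so the usual requirement $T\ge0$ fails. It also has $Q=-\frac1{10}$ and $L=0$, so~\eqref{c2} holds with equality. The price of using $Q$ appears on small positive triangles. As all three lengths tend to zero, $T\to0$ while $Q\to1$. The contraction inequality pays for these triangles, since $L\to-1$.
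\end{example}

\subsection{Verification of the conditions}

We first prove~\eqref{c1}, and then prove~\eqref{c2} for each of the four sign patterns.

\begin{lemma}\label{l:pair}
Condition~\eqref{c1} holds.
\end{lemma}

\begin{proof}
Suppose that both edges are positive. If they are short, then $D+\ell=2s+(1-3s)_+\ge\frac23>K$. If they are medium, then $D=2(f-t)\ge f\ge K$ by~\eqref{ft}. If they are long, then $D=-2t\ge0=K$.

If both edges are negative, then $D=4y-2f\ge0$. Here $K=0$ unless the edges are light, in which case $D=\frac52y\ge\frac32y^2=K$.

If $e$ is positive and $e'$ is negative, then $D=1+f(e')-f(e)\ge0$. By~\eqref{range}, their common length is less than $\frac34$. So $e'$ is not light, and $K=0$.
\end{proof}

\begin{lemma}\label{l:ppp}
Condition~\eqref{c2} holds for triangles with no negative edge.
\end{lemma}

\begin{proof}
Replacing each length $x$ by $\min\{x,\frac12\}$ preserves the triangle inequalities, leaves $Q$ and $L$ unchanged, and does not increase $T$. We may therefore assume $t_1\ge t_2\ge t_3\ge0$. Note that $L\le0$.

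\medskip\noindent\emph{(i) No edge is short.}
Dropping the nonnegative terms $t_kf_if_j$ from~\eqref{T} and using~\eqref{ft}, we get
\[
T\ge\sum_{i<j}(f_if_j-t_if_j-t_jf_i)=\frac13\sum_{i<j}f_if_j(1-t_i-t_j)\ge Q .
\]

\noindent\emph{(ii) Only $e_1$ is short.}
With $s=s_1\le\frac12$, we have
\[
T=(sf_2-t_2)+(sf_3-t_3)+(2-s)f_2f_3 .
\]
For $i\in\{2,3\}$, the triangle inequality gives $t_i-s\le t_3$. Hence, by~\eqref{ft},
\[
sf_i-t_i-K_{1i}=\tfrac13f_i\big(3s-t_i-2\max\{s,t_i\}\big)\ge-f_i(t_i-s)_+\ge-f_2t_3\ge-\tfrac12f_2f_3 .
\]
Since $K_{23}\le\frac13f_2f_3$, it follows that $T-Q\ge(\frac23-s)f_2f_3\ge0$.

\medskip\noindent\emph{(iii) Exactly $e_1$ and $e_2$ are short.}
The triangle inequality gives $t_1+t_2\le1+t_3$, so
\[
T=1-t_1-t_2-t_3+2f_3\ge2f_3-2t_3\ge2t_3 .
\]
On the other hand, $Q\le K_{12}\le\frac13(t_1+t_2-1)\le\frac13t_3$.

\medskip\noindent\emph{(iv) All edges are short.}
We have $T=s_1+s_2+s_3\ge2s_3$, while $Q\le\frac13+\frac23(1-2s_3)$ and $L\le3s_3-1$. Thus $Q+L\le\frac53s_3\le T$.
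\end{proof}

\begin{lemma}\label{l:ppn}
Condition~\eqref{c2} holds for triangles with exactly one negative edge.
\end{lemma}

\begin{proof}
Let $e_3$ be the negative edge, let $t_1\ge t_2$, and write $y=y_3$ and $g=f_3$. The triangle inequality gives
\begin{equation}\label{tri}
2y\ge t_1+t_2 .
\end{equation}
Moreover, $L=(1-3s_1)_++(1-3s_2)_+$ and
\begin{equation}\label{Tppn}
T=2y(f_1+f_2-f_1f_2)-f_1f_2-t_1f_2-t_2f_1+g\big((1+t_2)f_1+(1+t_1)f_2-t_1-t_2\big).
\end{equation}

\noindent\emph{(i) Both $e_1$ and $e_2$ are short.}
By~\eqref{tri}, $e_3$ is heavy. Hence $T=1+2y-t_1-t_2\ge1$ and $Q=\frac13(1-2s_2)$. By~\eqref{range}, we have $s_1+s_2\ge2x_3>\frac12$. If $s_2\ge\frac13$, then $Q+L\le\frac23s_1+(1-3s_1)_+\le1$. If $s_2<\frac13$, then $L=2-3(s_1+s_2)<\frac12$ and $Q\le\frac13$.

\medskip\noindent\emph{(ii) Only $e_1$ is short.}
Write $s=s_1$ and $t=t_2$. Then $T=2y-t+sg-(2-s)(1-g)f_2$, and~\eqref{tri} reads $2y\ge1-s+t$. Therefore
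\begin{equation}\label{oneshort}
T-L\ge\min\{2s,1-s\}+sg-(2-s)(1-g)f_2 .
\end{equation}

Suppose first that $e_2$ is long, so that $f_2=0$ and $T-L\ge0$. We have $Q=0$ unless $e_3$ is light. In that case $\frac25>2y>\frac12-s$, so $s>\frac1{10}$, and~\eqref{oneshort} gives $T-L>\frac15>y/2\ge Q$.

Suppose next that $e_2$ is medium. Then $y>\frac14$, so $Q=K_{12}\le0$. If $e_3$ is heavy, then $g=1$ and the right-hand side of~\eqref{oneshort} is nonnegative. If $e_3$ is moderate, then $t<s$ and $g\ge\frac58(1-s+t)$. For $s\le\frac13$, we have $g\ge\frac5{12}$ and
\[
(1-g)f_2\le\tfrac38t(3+5s-5t)=\tfrac98s-\tfrac38(s-t)(3-5t)\le\tfrac98s .
\]
Hence $T-L\ge(2+\frac5{12}-\frac94)s\ge0$. For $\frac13<s\le\frac12$, we have
\[
(1-g)f_2\le\frac{3t(11-10t)}{16(1+t)}\le\frac25 ,
\]
where the last inequality holds because $150t^2-133t+32$ has negative discriminant. Hence
\[
T-L\ge1-s+\tfrac58s(1-s)-\tfrac25(2-s)=\tfrac15+\tfrac1{40}s-\tfrac58s^2>0 .
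\]

\noindent\emph{(iii) The edge $e_1$ is not short and $e_2$ is long.}
Here $L=0$ and $Q\le0$. Since $t_2\le0$ and $f_1\ge t_1$, we have
\[
T=2yf_1-t_2(f_1+g-f_1g)+g(f_1-t_1)\ge0 .
\]

\noindent\emph{(iv) Both $e_1$ and $e_2$ are medium.}
Again $L=0$. Let $\tau=\frac12(t_1+t_2)\le y$, $\delta=\frac12(t_1-t_2)$, and $B=(1+t_1)(1+t_2)$. By~\eqref{ft},
\[
t_1f_2+t_2f_1=\tfrac13f_1f_2(2+2\tau),\qquad K_{12}\le\tfrac13f_1f_2(1-2\tau),
\]
so $t_1f_2+t_2f_1+K_{12}\le f_1f_2$. We substitute this bound and $y\ge\tau$ in~\eqref{Tppn}, and then use $t_1t_2=\tau^2-\delta^2$:
\begin{align}
B(T-K_{12})&\ge6\tau(2\tau-t_1t_2)-18t_1t_2+g\big(4\tau-4\tau^2+(12+4\tau)t_1t_2\big)\nonumber\\
&=2\tau(1+\tau)\big(2g(1+\tau)-3\tau\big)+\big(18+6\tau-g(12+4\tau)\big)\delta^2\nonumber\\
&\ge2\tau(1+\tau)\big(2g(1+\tau)-3\tau\big)+6\delta^2.\label{twomedium}
\end{align}

If $e_3$ is moderate or heavy, then $Q=K_{12}$ and $g\ge\max\{\frac14,\frac54\tau\}$. The first of these lower bounds gives $2g(1+\tau)\ge3\tau$ for $\tau\le\frac15$, and the second gives it for $\tau\ge\frac15$. Hence $T\ge Q$.

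If $e_3$ is light, then $g\ge\frac34\tau$, and~\eqref{twomedium} gives $B(T-K_{12})\ge-3\tau^2+6\delta^2$. Also $t_2\le\tau\le y<\frac15$ and $t_1<\frac25$. Since $t_1-\frac14\le\delta-\frac1{20}\le5\delta^2$, we have $\min\{\frac12,1-2t_1\}\ge\frac12-10\delta^2$. Therefore
\begin{align*}
-B(K_{13}+K_{23})&=3y\Big(t_1(1+t_2)\min\{\tfrac12,1-2t_1\}+\tfrac12t_2(1+t_1)\Big)\\
&\ge3y\tau-30y\,t_1(1+t_2)\,\delta^2\ \ge\ 3\tau^2-3\delta^2 .
\end{align*}
Adding the two estimates yields $B(T-Q)\ge3\delta^2\ge0$.
\end{proof}

\begin{lemma}\label{l:pnn}
Condition~\eqref{c2} holds for triangles with exactly two negative edges.
\end{lemma}

\begin{proof}
Let $e_1$ be the positive edge, write $s=s_1$ and $t=t_1$, and let $y_2\ge y_3$. The triangle inequality gives $2y_2\le2y_3+s$. We have $L=0$ and
\begin{equation}\label{Tpnn}
T=2f_1(y_2+y_3)-(t+f_1)(f_2+f_3)+(1+t)F_{23}+2(1-f_1)(y_2f_3+y_3f_2).
\end{equation}

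\noindent\emph{(i) The edge $e_2$ is heavy.}
Then $2y_2\ge1$, and hence $2y_3\ge1-s=t$. It follows that
\[
T=(f_3-t)+(2y_3-f_1)+2y_2(f_1+f_3-f_1f_3)-f_1f_3\ge2y_3-t+2f_3(1-f_1)\ge0 .
\]
The quantity $Q=K_{13}$ can be positive only if $e_1$ is short and $e_3$ is light, which is excluded by $2y_3\ge t$.

\medskip\noindent\emph{(ii) No edge is heavy and $e_1$ is not short.}
We have $t+f_1\le\frac32f_1$ and $1+t>0$, so~\eqref{Tpnn} gives
\[
T\ge f_1\big(2y_2-\tfrac32f_2\big)+f_1\big(2y_3-\tfrac32f_3\big)+2(1-f_1)(y_2f_3+y_3f_2).
\]
This is nonnegative because $f_i\le\frac54y_i$ for $i\in\{2,3\}$. Moreover $Q\le K_{23}$, which vanishes unless $e_2$ and $e_3$ are both light. In that case,
\[
T\ge\tfrac78f_1(y_2+y_3)+3(1-f_1)y_2y_3\ge3y_2y_3\ge K_{23}.
\]

\noindent\emph{(iii) No edge is heavy and $e_1$ is short.}
Let $b_i=2y_i-2f_i-K_{1i}$ for $i\in\{2,3\}$. Then $b_i\ge0$ if $e_i$ is light, and $b_i=-\frac25f_i$ if $e_i$ is moderate. By~\eqref{Tpnn} and $F_{23}\le f_3$,
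\[
T-Q=b_2+b_3+s(f_2+f_3-F_{23})+2F_{23}-K_{23}\ge b_2+b_3+sf_2+\tfrac{16}5f_2f_3-K_{23}.
\]
If $e_2$ and $e_3$ are both light, the right-hand side is at least $(\frac95-\frac32)y_2y_3\ge0$. If both are moderate, it is at least $\frac{16}5f_2f_3-\frac25(f_2+f_3)$, which is nonnegative because $f_2,f_3\ge\frac14$. If $e_2$ is moderate and $e_3$ is light, it is at least $f_2(s+\frac{12}5y_3-\frac25)$, which is nonnegative because $s+2y_3\ge2y_2\ge\frac25$.
\end{proof}

\begin{lemma}\label{l:nnn}
Condition~\eqref{c2} holds for triangles with three negative edges.
\end{lemma}

\begin{proof}
Let $y_1\ge y_2\ge y_3$. We have $L=0$, and $Q$ is the sum of $\frac32y_iy_j$ over the pairs of light edges.

Suppose that $e_1$ is heavy. Since $2y_1\ge1$ and $F_{23}\le\min\{f_2,f_3\}$,
\[
T=(2y_2-f_2)+(2y_3-f_3)+2y_1(f_2+f_3-F_{23})-F_{23}\ge(2y_2-f_2)+(2y_3-f_3)\ge0 .
\]
If $Q\ne0$, then $e_2$ and $e_3$ are light, and $T\ge\frac54y_2\ge\frac32y_2y_3=Q$.

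Now suppose that no edge is heavy. Write $f_i=\gamma_iy_i$, with $\gamma_i=\frac34$ for a light edge and $\gamma_i=\frac54$ for a moderate edge. With $k$ denoting the third index,
\[
T=\sum_{i<j}y_iy_j\Big(2\gamma_i+2\gamma_j-\tfrac85\gamma_i\gamma_j(1+2y_k)\Big).
\]
As $y_k<\frac12$, the coefficient of $y_iy_j$ is at least $0$ for two moderate edges, at least $1$ for a moderate and a light edge, and at least $\frac65$ for two light edges. If at most one edge is light, then $T\ge0=Q$. If exactly $e_2$ and $e_3$ are light, then $T\ge y_1y_2+\frac65y_2y_3\ge\frac32y_2y_3=Q$. If all edges are light, then $y_k<\frac15$, and every coefficient is at least $3-\frac9{10}\cdot\frac75>\frac32$.
\end{proof}

It remains to apply Lemma~\ref{l:cert} repeatedly.

\begin{proof}[Proof of Theorem~\ref{main}]
As long as the current instance is nonempty, compute an optimal solution $x$ of its LP relaxation and perform one of the following steps.
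\begin{enumerate}
\item If $x$ is not aligned, change one weight as in Proposition~\ref{p:flip}.
\item If $x$ is aligned, use Lemmata~\ref{l:cert}--\ref{l:nnn} to find a nonempty set $S$ of classes with $\Phi(S)\ge0$. Output the union of these classes as a cluster, and delete it from the instance.
\end{enumerate}
In Step~2, let $\lambda$ be the LP cost of the pairs meeting the cluster. These pairs cost at most $2\lambda$ in the output partition, with respect to the current weights. The restriction of $x$ to the remaining elements is feasible, so the LP value decreases by at least $\lambda$.

Thus the LP value never increases. Initially it is at most $\frac12\binom n2$, since $x\equiv\frac12$ is feasible. Step~2 is performed at most $n$ times. Step~1 changes a fractional weight at most $\binom n2$ times. Every other execution of Step~1 has $\eta=1$ and lowers the LP value by at least $\frac12$. Hence the algorithm stops after $O(n^2)$ steps, each of which takes polynomial time.

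We claim that, for every instance encountered, the clusters output from that point on have cost at most twice its LP value. This is trivial for the empty instance. Going backward, it is preserved across Step~1 by Proposition~\ref{p:flip}, and across Step~2 by the two bounds involving $\lambda$. Applied to the original instance, the claim gives a partition of cost at most $2\zlp$. Example~\ref{ex:star}, whose weights are binary, shows that no smaller constant is possible.
\end{proof}

Theorem~\ref{main} uses the triangle inequalities on all triples, and it allows no hard constraints on the partition. It leaves open the gap of the smaller LP that only covers inconsistent triangles. It also leaves open the gap when prescribed pairs must be separated, as two elements of the same object must be in joint object matching.

\begin{thebibliography}{99}
\footnotesize

\bibitem{AT26}
F.~Adriaens and N.~Tatti.
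Simple algorithms for bad triangle transversals with applications to correlation clustering.
arXiv:2602.04463, 2026.

\bibitem{ACN08}
N.~Ailon, M.~Charikar, and A.~Newman.
Aggregating inconsistent information: ranking and clustering.
\emph{Journal of the ACM}, 55(5), 2008.

\bibitem{BBC04}
N.~Bansal, A.~Blum, and S.~Chawla.
Correlation clustering.
\emph{Machine Learning}, 56:89--113, 2004.

\bibitem{CCLLNV24}
N.~Cao, V.~Cohen-Addad, E.~Lee, S.~Li, A.~Newman, and L.~Vogl.
Understanding the cluster linear program for correlation clustering.
In \emph{Proceedings of STOC}, 2024.

\bibitem{CGW05}
M.~Charikar, V.~Guruswami, and A.~Wirth.
Clustering with qualitative information.
\emph{Journal of Computer and System Sciences}, 71(3):360--383, 2005.

\bibitem{CMSY15}
S.~Chawla, K.~Makarychev, T.~Schramm, and G.~Yaroslavtsev.
Near optimal LP rounding algorithm for correlation clustering on complete and complete $k$-partite graphs.
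In \emph{Proceedings of STOC}, 2015.

\bibitem{CLLN23}
V.~Cohen-Addad, E.~Lee, S.~Li, and A.~Newman.
Handling correlated rounding error via preclustering: a 1.73-approximation for correlation clustering.
In \emph{Proceedings of FOCS}, 2023.

\bibitem{CLN22}
V.~Cohen-Addad, E.~Lee, and A.~Newman.
Correlation clustering with Sherali--Adams.
In \emph{Proceedings of FOCS}, 2022.

\bibitem{DK21}
A.~De Rosa and A.~Khajavirad.
Efficient joint object matching via linear programming.
arXiv:2108.11911, 2021.

\bibitem{GS26}
D.~Garc\'ia-Soriano and A.~Schohn.
Approximate dual separation for the cluster LP: a 1.387-approximation for correlation clustering.
arXiv:2607.27829, 2026.

\bibitem{GW90}
M.~Gr\"otschel and Y.~Wakabayashi.
Facets of the clique partitioning polytope.
\emph{Mathematical Programming}, 47:367--387, 1990.

\bibitem{Jain01}
K.~Jain.
A factor 2 approximation algorithm for the generalized Steiner network problem.
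\emph{Combinatorica}, 21(1):39--60, 2001.

\bibitem{Raz07}
A.~Razborov.
Flag algebras.
\emph{Journal of Symbolic Logic}, 72(4):1239--1282, 2007.

\bibitem{vZW09}
A.~van Zuylen and D.~P. Williamson.
Deterministic pivoting algorithms for constrained ranking and clustering problems.
\emph{Mathematics of Operations Research}, 34(3):594--620, 2009.

\bibitem{VGW18}
N.~Veldt, D.~F. Gleich, and A.~Wirth.
A correlation clustering framework for community detection.
In \emph{Proceedings of the World Wide Web Conference}, 2018.

\end{thebibliography}

\end{document}
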